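\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newcommand{\Fl}{{\mathcal F\ell}}
\newcommand{\LG}{\check G}\newcommand{\LB}{\check B}\newcommand{\LT}{\check T}
\newcommand{\LU}{\check U}\newcommand{\LP}{\check P}
\newcommand{\bI}{\mathbf I}\newcommand{\OO}{\mathbb O}\newcommand{\VV}{\mathbb V}
\newcommand{\cO}{\mathcal O}\newcommand{\D}{\mathcal D}\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}\newcommand{\cI}{\mathcal I}
\newcommand{\Y}{\mathcal Y}\newcommand{\U}{\mathcal U}
\newcommand{\sT}{\mathsf T}\newcommand{\sB}{\mathsf B}
\newcommand{\m}{\mathfrak m}\newcommand{\bo}{\mathbf o}
\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}\newcommand{\Om}{\Omega}
\newcommand{\DIW}{D_{\mathcal{IW}}}\newcommand{\hD}{\widehat D_{\mathcal{IW}}}
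\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Ann}{Ann}
\newcommand{\Id}{\mathrm{Id}}

\title[Iwahori--Whittaker sheaves and the dual group]
{Iwahori--Whittaker sheaves and the Langlands dual group: all groups and all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let $G$ be a connected reductive group over a complete discretely valued field with algebraically closed residue field of characteristic $p$, and let $\ell\ne p$. We identify Iwahori--Whittaker sheaves on the affine flag variety of $G$, with integral, modular or rational $\ell$-adic coefficients and any tame monodromy, with coherent sheaves on a twisted multiplicative Springer resolution for the dual group. There is no restriction on $\ell$, on the ramification of $G$, or on the characteristic of the field.
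\end{abstract}

\section{Introduction}

\subsection{Basic notations and motivation}
Let $F$ be a complete discretely valued field whose residue field $k$ is algebraically closed of characteristic $p>0$. Let $G$ be a connected reductive group over $F$, with loop group $\mathbf G_F$ and affine flag variety $\Fl$. If $F$ has characteristic zero these are perfect ind-schemes \cite{Zh,BS1}. Fix a prime $\ell\ne p$ and the ring of integers $\OO$ of a finite extension of $\mathbb Q_\ell(\mu_p)$. The coefficient ring $E$ is $\OO$, its residue field, or its field of fractions.

Arkhipov and Bezrukavnikov \cite[Theorem 3]{AB} identified the derived category of Iwahori--Whittaker sheaves on $\Fl$ with the derived category of equivariant coherent sheaves on the Springer resolution $\tilde{\mathcal N}$ of the dual group. In their theorem $G$ is split, $F$ has equal characteristic, the coefficients are $\overline{\mathbb Q}_\ell$, and there is no monodromy. Theorem \ref{main} below removes all four hypotheses at once.

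\subsubsection{}
Each hypothesis has been relaxed before. For split groups, modular coefficients were treated by Achar and Riche \cite{AR} for $GL_n$, and by Bezrukavnikov and Riche \cite{BR2} for $\ell$ above a bound close to the Coxeter number. Dhillon and Taylor \cite{DT}, using \cite{Ta}, obtained integer coefficients and universal monodromy for split groups in the Betti setting. Split groups in mixed characteristic, with $\overline{\mathbb Q}_\ell$ coefficients, were treated in \cite{ALWY} outside types $E_8,F_4,G_2$, and in \cite{Ba}. The closest result for non-split groups is due to \c{C}ilo\u{g}lu \cite{Ci}. It covers tamely ramified groups in equal characteristic, with $\overline{\mathbb Q}_\ell$ coefficients and no monodromy. Monodromic Hecke categories of twisted loop groups, with coefficients of characteristic other than $2$, are described by Soergel bimodules in \cite{DLYZ}, where a spectral description is announced for a sequel.

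To my knowledge Theorem \ref{main} is new for ramified groups as soon as the coefficients are integral or modular, and it is new for wildly ramified groups even over $\overline{\mathbb Q}_\ell$. It includes the primes dividing the degree of ramification, such as $\ell=2$ for unitary groups and $\ell=3$ for triality.

\subsubsection{Informal summary}
We do not use central sheaves. We deform both categories over a completion $R$ of the ring of monodromy operators, and show that both satisfy three axioms. The axioms ask for standard objects, costandard objects, and one reflection functor for each wall of an alcove. They involve no braid relations, and they determine the category (Theorem \ref{unique}).

Describing tilting objects by an exact functor to $R$-modules is the method of Soergel \cite{So}; see also \cite{BY,Ro,DLYZ}. The target of our functor is a multiplicative, one-sided form of Abe's category \cite{Abe}. On the coherent side, the reflection functors are twisted multiplicative versions of those in \cite{BR1}. Standard objects are obtained by mutating line bundles, as in \cite{Be}, and tilting objects by applying reflection functors, as in \cite{MR}. Two further ingredients are needed. One is to order line bundles by their distance to a moving point of the apartment. The other is a reflection functor for the affine wall of an odd unitary group, which is not conjugate to a finite wall.

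\subsection{More notations}\label{nota}
The group $G$ is quasi-split; let $T$ be a maximal torus in a Borel subgroup. Let $\Gamma$ be the absolute Galois group of $F$. It acts on the pinned dual group $\LG$ over $\OO$. Let $\LB=\LT\LU$ be the Borel subgroup with negative roots, so that dominant characters give semiample line bundles on $\LG/\LB$. Put $\La=X_*(T)_\Gamma$, the character group of the diagonalizable group scheme $\LT^\Gamma$. We write $\mu\preceq\la$ if $\la-\mu$ is a sum of classes of positive roots of $\LG$.

Let $\tau$ be a pinned automorphism of the simply connected group $\LG_{sc}$ with the same orbits on simple roots as $\Gamma$. If $G$ is tamely ramified, a generator of tame inertia will do. In general $\tau$ exists because every group of automorphisms of a connected Dynkin diagram has a cyclic subgroup with the same orbits. Let $t\in\LT_{sc}(\OO)$ be an element whose reduction has order prime to $p$. Define
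$$\U_t=(t\LU\tau)_E\,/\,(\LT^\Gamma\ltimes\LU),$$
the quotient stack of the coset $t\LU\tau\subset\LG_{sc}\rtimes\langle\tau\rangle$ under conjugation. Each $\la\in\La$ gives a line bundle $\cO(\la)$ on $\U_t$.

\subsection{Iwahori--Whittaker category}
As origin of the apartment we take a special vertex at which the roots of the reductive quotient are the non-divisible relative roots. Such vertices exist; they are called extra special in \cite{KP}. The condition only matters for odd unitary groups. Let $A$ be the antidominant alcove at the origin, $\bI$ its Iwahori subgroup, and $\bI_u$ the pro-unipotent radical of $\bI$. The Iwahori--Weyl group is $W=\La\rtimes W_f$. We write $w_\la\in W$ for the element attached to $\la$, normalized to act on the apartment by $-\la$.

The torus $S=\bI/\bI_u$ has cocharacter lattice $X_*(T)^\Gamma$. Fix a generator of the tame fundamental group of $\mathbb G_m$. Then $t$, regarded as a character of $X_*(T)^\Gamma$, defines a multiplicative rank one local system $\cL_t$ on $S$.

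Let $\bI_u^-$ be the pro-unipotent radical of the Iwahori subgroup of $-A$. Let $\psi:\bI_u^-\to\mathbb G_a$ be a generic character of its image in the reductive quotient at the origin. Let $\DIW(t)$ be the category of constructible complexes of $E$-modules on $\mathbf G_F/\bI_u$ which are equivariant for $(\bI_u^-,\psi^*\mathrm{AS})$ on the left and for $(S,\cL_t)$ on the right. Here $\mathrm{AS}$ is a nontrivial Artin--Schreier sheaf. For $t=1$ this is the usual Iwahori--Whittaker category on $\Fl$.

The $\bI_u^-$-orbits on $\Fl$ are affine spaces indexed by $W$. An orbit carries nonzero equivariant sheaves exactly when its index is minimal in its coset $W_fw_\la$; the stabilizer computation is that of \cite[Lemma 2]{AB}. We call such orbits \emph{relevant} and label them by $\la\in\La$. They give standard and costandard perverse sheaves $\Delta_\la,\nabla_\la$.

Let $j_{w!},j_{w*}$ be the standard and costandard $\bI$-equivariant sheaves on $\Fl$. The Wakimoto sheaves are $J_{\mu-\nu}=j_{w_{-\nu}!}*j_{w_\mu*}$ for dominant $\mu,\nu$. They satisfy $J_\la*J_\mu\cong J_{\la+\mu}$.

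\begin{Thm}\label{main}
For all $F$, $G$, $\ell$, $E$ and $t$ as above there is an $E$-linear triangulated equivalence
$$\Phi:D^b\Coh(\U_t)\xrightarrow{\ \sim\ }\DIW(t).$$
If $t=1$, then $\Phi(\cO(\la))\cong\Delta_0*J_\la$ for all $\la\in\La$.
\end{Thm}

\begin{Rem}
If $G$ is split then $\U_1=\LU/\LB$. In characteristic zero the logarithm identifies this with $\tilde{\mathcal N}/\LG$, as in \cite{AB}.

If the order of $\tau$ is invertible in $E$, then $\U_1\cong\LU^\tau/(\LT^\Gamma\ltimes\LU^\tau)$. Indeed, twisted conjugation $\LU\times^{\LU^\tau}\LU^\tau\to\LU$ is \'etale at the origin and commutes with a contracting $\mathbb G_m$-action, so it is an isomorphism. In characteristic zero this is the Springer stack of $\LG^\Gamma$ found in \cite{Ci}.
\end{Rem}

\begin{Rem}
On each component of $\Fl$, the torsor $\mathbf G_F/\bI_u$ is induced from the corresponding torus of the simply connected cover of $G$. So the category attached to a tame character of $S$ depends only on its pull-back to that torus. After enlarging $\OO$, any such pull-back comes from some $t$. Thus the theorem covers all tame monodromies.
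\end{Rem}

\begin{Rem}
The paper \cite{AB} also constructs a monoidal functor to $\bI$-equivariant sheaves, and identifies the Iwahori--Whittaker category with a Serre quotient of $\bI$-equivariant perverse sheaves. Those statements are not extended here. Where both are defined, $\Phi$ and the functor of \cite{AB} agree on line bundles; no finer comparison is claimed.
\end{Rem}

\subsection{The deformed equivalence}
Assume that $G$ is adjoint, so that $\LG=\LG_{sc}$. Put $R_0=\OO[X_*(T)^\Gamma]$; then $\Spec R_0=\LT/(1-\tau)\LT$. Let $R$ be the completion of $R_0$ along the $W_f$-orbit of the closed point defined by $t$. It is a finite product of power series rings over $\OO$. Let $\m$ be its radical and $K$ its total ring of fractions. Set
$$\Y=(\LB\tau\times_{\Spec R_0}\Spec R)/\LB .$$
The tautological character of $X_*(T)^\Gamma$ defines a rank one local system $\cL$ of $R$-modules on $S$. Define $\hD$ like $\DIW(t)$, using $\cL$ and $\m$-adic constructible complexes \cite[\S6]{BS2}.

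\begin{Thm}\label{deformed}
For adjoint $G$ there is an $R$-linear equivalence $D^b\Coh(\Y)\cong\hD$.
\end{Thm}

Until section \ref{general} the group $G$ is adjoint. All functors between derived categories are derived.

\section{Comparison of anti-spherical categories}

\subsection{Walls}
The group $\La$ is now a lattice in the apartment, on which we fix a $W_f$-invariant Euclidean metric. The reflections in $W$ generate $Q\rtimes W_f$, where $Q$ is spanned by the classes of the roots of $\LG$ \cite{HR}.

Let $\bo=\{\al_i\}$ be an orbit of $\tau$ on simple roots. Its elements have a common class $\al\in\La$, and these classes form a basis of $Q$. The orbit gives a simple reflection $x\mapsto x-\al^*(x)\al$ in $W_f$. The walls parallel to $\ker\al^*$ are therefore $H_{\al,j}=\{\al^*=j\}$, $j\in\mathbb Z$. We say that $\bo$ is of the \emph{first kind} if its roots are pairwise orthogonal. Otherwise $\bo$ is a union of diagrams $A_2$, and is of the \emph{second kind}. Put $y=e^{\sum\al_i}\in R_0$.

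For a wall $H$, let $a^\vee\in X_*(T)^\Gamma$ be a coroot of the reductive quotient at a general point of $H$. Put $\ep_H=1-e^{a^\vee}$. This non-zero-divisor is defined up to a unit, and $\ep_{wH}=w(\ep_H)$. The reflection in $H$ acts trivially on $R/\ep_H$. We have
\begin{equation}\label{eps}
(\ep_{H_{\al,0}},\ \ep_{H_{\al,1}})=
\begin{cases}(1-y,\ 1-y)&\text{for the first kind,}\\
(1-y^2,\ 1-y)&\text{for the second kind.}\end{cases}
\end{equation}
Indeed, in the first case the relative root $a$ is not multipliable, and $a^\vee=\sum\al_i$. In the second case $(2a)^\vee=\sum\al_i$. The parallel walls then carry $a$ and $2a$ alternately \cite[1.15]{Ti}, and $H_{\al,0}$ carries $a$ by our choice of origin.

Below $s$ denotes the reflection in a wall of $A$, and $\ep_s$ the element attached to that wall. We transport the Bruhat order from $W/W_f$ to $\La$ and denote it by $\le$. It is generated by the relations $\la<r\la$, where $r$ is a reflection whose wall has $\la$ and $A$ strictly on the same side. The minimal elements are those in $\bar A$. An \emph{ideal} is a finite lower set for $\le$. For each $s$, every ideal lies in an $s$-stable one.

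\subsection{The axioms}
An \emph{anti-spherical category} is an idempotent complete $R$-linear triangulated category $\D$, admitting a stable $\infty$-categorical enhancement, with objects $\Delta_\la,\nabla_\la$ ($\la\in\La$) and triangulated endofunctors $\sT_s,\Theta_s$ such that:
\begin{enumerate}
\item[(A1)] The $\Delta_\la$ generate $\D$ as a thick subcategory. The module $\Hom^\bullet(\Delta_\la,\nabla_\mu)$ is $R$ in degree $0$ if $\la=\mu$, and is zero otherwise. For $\la\in\bar A$ we have $\Delta_\la\cong\nabla_\la$.
\item[(A2)] $\sT_s$ is an $s$-semilinear autoequivalence. If $s\la\ge\la$, then $\sT_s\nabla_\la\cong\nabla_{s\la}$ and $\sT_s^{-1}\Delta_\la\cong\Delta_{s\la}$.
\item[(A3)] There are functorial exact triangles
$$M\xrightarrow{\,i\,}\Theta_sM\xrightarrow{\,q\,}\sT_sM\to,\qquad
\sT_s^{-1}M\to\Theta_sM\xrightarrow{\,c\,}M\to,$$
and $ci$ is multiplication by $\ep_s$, up to a unit of $R$.
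\end{enumerate}
By the octahedral axiom, $\sT_s^{-1}M\to\sT_sM$ has the same cone as $ci$. Conversely, suppose we are given a triangle of enhanced functors
\begin{equation}\label{tri}
\sT_s^{-1}\to\sT_s\to\Id\otimes_RR/\ep_s\to.
\end{equation}
Then the fiber product of $\Id$ and $\sT_s$ over the third term satisfies (A3).

For a word $\underline w=(\la_0;s_1,\dots,s_n)$ with $\la_0\in\La\cap\bar A$, put $X_{\underline w}=\Theta_{s_n}\cdots\Theta_{s_1}\Delta_{\la_0}$. Let $\mathcal T$ be the full subcategory of finite sums of these objects.

\begin{Thm}\label{unique}
The $R$-linear category $\mathcal T$, with its objects $X_{\underline w}$, is the same for all anti-spherical categories, up to equivalence. The category $\D$ is the idempotent completion of the homotopy category $K^b(\mathcal T)$. The resulting equivalence between two anti-spherical categories preserves $\Delta_\la$ and $\nabla_\la$.
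\end{Thm}

The proof occupies the rest of this section.

\subsection{Highest weight structure}\label{hw}
By (A2) and (A3), $\Theta_s\Delta_\la$ is an extension of $\Delta_\la$ and $\Delta_{s\la}$ in some order, and likewise for $\nabla$. Hence $X_{\underline w}$ is filtered both by standard and by costandard objects. So for $X,X'\in\mathcal T$ the module $\Hom^\bullet(X,X')$ is free of finite rank and lies in degree $0$.

A shortest word leading from $\bar A$ to $\la$ gives an object $X_\la$. In both of its filtrations the index $\la$ occurs once and all other indices are smaller. Thus for an ideal $\Om$ the three families $\Delta_\la$, $\nabla_\la$, $X_\la$ ($\la\in\Om$) generate the same thick subcategory $\D_\Om$. For $\la\notin\Om$ we get
$$\Hom^\bullet(\Delta_\la,\D_\Om)=0=\Hom^\bullet(\D_\Om,\nabla_\la).$$
We can therefore reorder the filtration to obtain a triangle
\begin{equation}\label{DX}
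\Delta_\la\to X_\la\to N\to,
\end{equation}
with $N$ filtered by the $\Delta_\mu$, $\mu<\la$. In particular $\Hom^\bullet(\Delta_\la,\Delta_\la)=R$.

\begin{Lem}\label{qh}
$\D_\Om\cong D^b(\A_\Om)$, where $\A_\Om$ is a highest weight category over $R$, in the sense of \cite[\S4.1]{Ro}, with standard objects $\Delta_\la$, $\la\in\Om$.
\end{Lem}

\begin{proof}
By induction on $\Om$ we construct objects $P_\mu$, $\mu\in\Om$, with two properties. First, $P_\mu$ is an extension of $\Delta_\mu$ by an object filtered by the $\Delta_\nu$, $\nu>\mu$. Second, for all $\nu\in\Om$ the module $\Hom^\bullet(P_\mu,\Delta_\nu)$ is finite projective and lies in degree $0$.

Let $\la\in\Om$ be maximal, and put $P_\la=\Delta_\la$. For $\mu\ne\la$ let $P'$ be the object constructed for $\Om\setminus\{\la\}$. By \eqref{DX}, $\Hom^i(P',\Delta_\la)$ is finitely generated and vanishes for $i\ne0,1$. It vanishes for all $i$ unless $\mu<\la$. Generators of $\Hom^1$ define an extension $\Delta_\la^{\oplus n}\to P_\mu\to P'$ with $\Hom^i(P_\mu,\Delta_\la)=0$ for $i\ne0$. The groups $\Hom^\bullet(-,\Delta_\nu)$ with $\nu\ne\la$ are unchanged. Finally, $\Hom(P_\mu,\Delta_\la)$ is projective, being the kernel of the surjection of projective modules $\Hom(P_\mu,X_\la)\to\Hom(P_\mu,N)$.

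The sum of the $P_\mu$ generates $\D_\Om$ and has no self-maps of nonzero degree. So $\D_\Om$ is the category of perfect complexes over its endomorphism algebra. The two properties say that this algebra is split quasi-hereditary. It has finite global dimension because $R$ is regular \cite[\S4.1]{Ro}.
\end{proof}

The resulting $t$-structures are compatible. Their union has heart $\A=\bigcup\A_\Om$, and $\D^{\le0}$ is generated under extensions and summands by the $\Delta_\la[n]$, $n\ge0$.

It follows that $\Theta_s$ is right $t$-exact. By (A3) so is $\sT_s$. Hence $\sT_s^{-1}$ is left $t$-exact, and by (A3) again $\Theta_s$ is $t$-exact. For $M\in\A$, the complex $\sT_s^{-1}M$ therefore lies in degrees $0,1$, and its $H^1$ is a quotient of $M$.

Write $\bar M=M/\m M$ for $M\in\A$. The object $\bar\Delta_\la$ is obtained from $\Delta_\la$ by successive cones along a regular sequence generating $\m$. So (A2) gives
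\begin{equation}\label{bar}
\sT_s^{-1}\bar\Delta_\la\cong\bar\Delta_{s\la}\qquad\text{for }s\la\ge\la.
\end{equation}
We have $\bar\Delta_\la=\bigoplus_\chi\bar\Delta_{\la,\chi}$, a sum over the maximal ideals $\chi$ of $R$. Each summand has a simple head $L_{\la,\chi}$, and its other composition factors have smaller index.

\subsection{The functor $\VV$}
Call $L_{\la,\chi}$ \emph{clean} if it equals $\bar\Delta_{\la,\chi}$. Let $P_\Om$ be the projective cover in $\A_\Om$ of the sum of its clean simple objects. For $\Om\subset\Om'$, the largest quotient of $P_{\Om'}$ lying in $\A_\Om$ is isomorphic to $P_\Om$. Fixing such surjections along a cofinal chain of ideals, we obtain a cohomological functor $\VV$ from $\D$ to finite $R$-modules. Its restriction to $\D_\Om$ is $\Hom(P_\Om,-)$.

\begin{Lem}\label{TP}
If $\Om$ is $s$-stable, then $\sT_sP_\Om\cong P_\Om$. Hence $\VV\sT_s$ and $\VV$ are semilinearly isomorphic on $\D_\Om$.
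\end{Lem}

\begin{proof}
By (A3), $\sT_s^{\pm1}$ preserve $\D_\Om$. Over the factors of $R$ where $\ep_s$ is a unit we have $\sT_s\cong\sT_s^{-1}$. There $\sT_s$ is $t$-exact, and by \eqref{bar} it permutes the $\bar\Delta_{\la,\chi}$. So it permutes the clean simple objects and their projective covers.

Now let $\ep_s\in\chi$, so that $s\chi=\chi$. For $s\la\ge\la$ put $M=\bar\Delta_{\la,\chi}$ and $M'=\bar\Delta_{s\la,\chi}$. We have an exact sequence
$$0\to M'\to\Theta_sM\xrightarrow{c}M\to0.$$
The map $i:M\to\Theta_sM$ is nonzero. Otherwise $\sT_sM\cong\Theta_sM\oplus M[1]$ would be decomposable, while $M$ is not. Since $ci=0$, we get a nonzero map $M\to M'$. If $s\la>\la$, this shows that $M'$ is not simple. Consequently a clean $L=L_{\la,\chi}$ has $s\la\ge\la$, and $\sT_s^{-1}L$ is an object of $\A$ containing $L$.

Let $P$ be the projective cover of $L$ in $\A_\Om$, and let $L'\in\A_\Om$ be simple. Then
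$$\Hom^n(\sT_sP,L')\cong\Hom(P,H^n(\sT_s^{-1}L')).$$
This vanishes for $n\ne0,1$. It also vanishes for $n=1$, because $H^1(\sT_s^{-1}L')$ is $0$ or $L'$, and is $0$ when $L'=L$. So the minimal projective resolution of $\sT_sP$ is concentrated in degree $0$. Thus $\sT_sP$ is an indecomposable projective. It maps nontrivially to $L$, so it is isomorphic to $P$.
\end{proof}

\begin{Lem}\label{socle}
a) $\VV(\Delta_\la)\cong R$.

b) If $M\in\A$ and $\VV(M)=0$, then $\Hom(M,\bar\Delta_\la)=0$.
\end{Lem}

\begin{proof}
For $\la\in\bar A$ we have $P_{\{\la\}}=\Delta_\la$, and $\bar\Delta_\la$ is a sum of clean simple objects. Both claims follow in this case. We now pass from $\la$ to $s\la>\la$. For (a) use Lemma \ref{TP} and (A2). For (b), by \eqref{bar} and right exactness of $\sT_s$,
$$\Hom(M,\bar\Delta_{s\la})\cong\Hom(H^0(\sT_sM),\bar\Delta_\la),$$
and $\VV(H^0(\sT_sM))=0$ by Lemma \ref{TP}.
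\end{proof}

After tensoring all Hom modules with $K$ we have $\sT_s\cong\sT_s^{-1}$. Hence $\sT_s\Delta_\la\cong\Delta_{s\la}$ and $\Delta_\la\cong\nabla_\la$ for all $\la$ over $K$. By (A1), over $K$ every object splits into isotypic components indexed by $\La$. Thus $\VV(M)\otimes K$ has a functorial $\La$-grading. Let $\mathcal C$ be the category of finite projective $R$-modules $M$ with a $\La$-grading on $M\otimes K$. Morphisms are $R$-linear maps preserving the grading.

\begin{Prop}\label{ff}
The functor $\VV:\mathcal T\to\mathcal C$ is fully faithful.
\end{Prop}

\begin{proof}
Let $X,X'\in\mathcal T$. By Lemma \ref{socle}(a), $\VV X$ and $\VV X'$ are free. Moreover $\Hom(X,X')\otimes K$ maps isomorphically onto the graded maps $\VV X\otimes K\to\VV X'\otimes K$.

Since $\Hom^\bullet(X,X')$ is free and lies in degree $0$, its reduction modulo $\m$ is $\Hom(X,\bar X')$. The object $\bar X'$ is filtered by the $\bar\Delta_\la$. By Lemma \ref{socle}(b), $\VV$ does not kill the image of a nonzero map $X\to\bar X'$. So $\Hom(X,X')\to\Hom_R(\VV X,\VV X')$ is injective modulo $\m$, and hence split injective. Its image is then the intersection of the target with the $K$-span of the image. This intersection is the set of graded maps.
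\end{proof}

For $M\in\mathcal C$ define
$$\sB_sM=\{(m,m')\in M\oplus M\mid m-m'\in\ep_sM\},\qquad r(m,m')=(rm,s(r)m').$$
The component of degree $\la$ in $\sB_sM\otimes K$ is $(M\otimes K)^\la\oplus(M\otimes K)^{s\la}$.

\begin{Prop}\label{VB}
For $X\in\mathcal T$ we have $\VV(\Theta_sX)\cong\sB_s\VV(X)$ in $\mathcal C$.
\end{Prop}

\begin{proof}
Let $M\in\A$. By Lemma \ref{TP}, $\VV$ turns both triangles of (A3) into short exact sequences. So $c$ induces a natural surjection
$$\gamma:\VV(\sT_sM)=\VV(\Theta_sM)/i\VV(M)\to\VV(M)/\ep_s.$$
We claim that there is a natural semilinear isomorphism $\eta:\VV\to\VV\sT_s$ on $\A$ such that $\gamma\eta$ is the projection.

First work on $\A_\Om$ with $\Om$ stable under $s$, and take any isomorphism $\eta_0$ from Lemma \ref{TP}. By the Yoneda lemma, $\gamma\eta_0$ is precomposition with an element of $\End(P_\Om)/\ep_s$. This element is invertible because $\gamma\eta_0$ is onto for $M=P_\Om$. It lifts to a unit $u$ of the semilocal ring $\End(P_\Om)$. Then $\eta(f)=\eta_0(fu^{-1})$ has the required property.

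The set of all such $\eta$ on $\A_\Om$ is a closed subset of the profinite module $\Hom(P_\Om,\sT_sP_\Om)$. An inverse limit of nonempty compact sets is nonempty, which proves the claim.

Since $\VV(X)$ is torsion-free, $(c,\eta^{-1}q)$ identifies $\VV(\Theta_sX)$ with $\sB_s\VV(X)$. The gradings agree because $\eta$ is natural and $\sT_s\Delta_\la\cong\Delta_{s\la}$ over $K$.
\end{proof}

\subsubsection{Proof of Theorem \ref{unique}}
By Propositions \ref{ff} and \ref{VB}, $\mathcal T$ is equivalent to the full subcategory of $\mathcal C$ formed by sums of the objects $\sB_{s_n}\cdots\sB_{s_1}R$, with $R$ placed in degree $\la_0$. This description does not involve $\D$.

The objects of $\mathcal T$ generate $\D$ and have no maps of nonzero degree. So the realization functor $K^b(\mathcal T)\to\D$ is an equivalence after idempotent completion. Finally, $\Delta_\la$ and $\nabla_\la$ are the projections of $X_\la$ to the left and right orthogonals of the subcategory generated by the $X_\mu$, $\mu<\la$. \qed

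\section{Reflection functors on the Iwahori--Whittaker category}\label{constr}

\begin{Prop}\label{IW}
The category $\hD$ is anti-spherical.
\end{Prop}

The rank one computations are the usual ones; compare \cite[\S3]{LY} for field coefficients.

\begin{proof}
The torsor $\mathbf G_F/\bI_u\to\Fl$ is Zariski locally trivial, so we regard our complexes as twisted sheaves on $\Fl$. On a relevant orbit, equivariant complexes form the category $D^b(R\text{-mod})$. If $\la\in\bar A$, the closure of its orbit contains no other relevant orbit. This gives (A1).

Let $\mathbf P_s$ be the minimal parahoric subgroup, and $j$ the embedding of the open cell into $\mathbf P_s/\bI=\mathbb P^1$. The cell carries a twisted rank one local system $\cK$, equivariant for $\cL$ on the left and for $s^*\cL$ on the right. Pulling back to $SL_2$ shows that its monodromy around the closed cell is $e^{\pm a^\vee}$.

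Convolution with $j_*\cK[1]$ takes $\cL$-twisted sheaves to $s^*\cL$-twisted ones. Let $\sT_s$ be this convolution followed by restriction of scalars along $s:R\to R$. It is a semilinear endofunctor of $\hD$. Define $\sT_s'$ in the same way from $j_!\cK[1]$.

Consider the convolution of the two kernels, in either order. Its stalk on the open cell is the cohomology of a tame rank one local system on $\mathbb G_m$, extended by $!$ at one end and by $*$ at the other. This vanishes. Its stalk on the closed cell is $R\Gamma_c(\mathbb A^1,R)[2]\cong R$. Hence $\sT_s'=\sT_s^{-1}$.

The cone of $j_!\cK[1]\to j_*\cK[1]$ is supported on the closed cell, with stalk $R/\ep_s$ in degree $0$. So it is $\cL/\ep_s\cL$. As $s$ acts trivially on $R/\ep_s$, we obtain the triangle \eqref{tri}, and hence (A3).

It remains to check (A2). If $s\la>\la$, convolution maps the twisted product of the orbit $\la$ with the open cell isomorphically onto the orbit $s\la$. This gives both isomorphisms.

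Let $s\la=\la$, and consider the union of the fibers of $\Fl\to\mathbf G_F/\mathbf P_s$ which meet the orbit $\la$. It consists of that orbit and one irrelevant orbit. So $\Delta_\la$ and $\nabla_\la$ have the same restriction $M$ to this union. Each fiber meets the relevant orbit in an affine line, on which $M$ is an Artin--Schreier sheaf. Up to the shift by the dimension of the orbit, the stalk of $\sT_s^{-1}M$ there is therefore
$$R\Gamma_c(\mathbb G_m,\mathrm{AS}\otimes\cK')[1],$$
with $\cK'$ tame of rank one. This complex is free of rank one in degree $0$, as one checks modulo $\m$ by the Euler characteristic formula. So $\sT_s^{\pm1}M\cong M$. Convolution commutes with $!$ and $*$ extension from a union of fibers, and (A2) follows.
\end{proof}

\section{Construction of the reflection functors on coherent sheaves}

In this section $\D=D^b\Coh(\Y)$.

\begin{Prop}\label{coh}
The category $\D$ is anti-spherical.
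\end{Prop}

\subsection{Plan of the construction}
Line bundles form an exceptional collection in $\D$ (section \ref{line}). A computation in rank one gives a functor for each wall $H_{\al,0}$ and $H_{\al,1}$ (sections \ref{rankone}--\ref{affine}). In section \ref{mut} we mutate the line bundles according to their distance from a point $x$. We show that the result is constant as $x$ varies in $A$, and deduce the axioms.

\subsection{Line bundles}\label{line}
The map $\LT\to\Spec R_0$ has a section, and conjugation by $\LT$ is transitive on the fibers of $\LT\tau\to\Spec R_0$, with stabilizer $\LT^\tau$. Hence
$$\Y\cong(\mathbf t\LU\tau)_R/(\LT^\tau\ltimes\LU)$$
for some $\mathbf t\in\LT(R)$. Likewise $\Y\otimes_RE\cong\U_t$. So $\Y$ carries line bundles $\cO(\la)$, $\la\in\La$.

\begin{Lem}\label{exc}
a) The complex $\RHom(\cO(\la),\cO(\mu))$ is perfect over $R$. It vanishes unless $\mu\preceq\la$, and equals $R$ if $\mu=\la$.

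b) The $\cO(\la)$ generate $\D$ as a thick subcategory.

The same holds for $\U_t$ over $E$, for any $G$.
\end{Lem}

\begin{proof}
a) The complex is the weight $\la-\mu$ part of the normalized Hochschild complex of $\LU$ with coefficients in the functions on $\mathbf t\LU\tau$. Functions on $\LU$ and on $\mathbf t\LU\tau$ form polynomial rings whose generators have weights $\succ0$. So each weight part is a finite complex of finite free modules, with the stated vanishing.

b) We argue as in \cite{AB}. By regularity, every equivariant coherent sheaf has a finite resolution by equivariant vector bundles. Let $M$ be the module of sections of such a bundle, and $\nu$ a weight of $M$ of minimal height. Then $\LU$ fixes $M_\nu$. By the graded Nakayama lemma, $M_\nu$ is projective over the coefficient ring and generates a subbundle. Now use induction on the rank.
\end{proof}

For a finite set $\Om\subset\La$, let $\langle\Om\rangle$ be the thick subcategory generated by the $\cO(\la)$, $\la\in\Om$. It is admissible by Lemma \ref{exc}(a). We write $M\equiv M'$ mod $\Om$ if $M$ and $M'$ are isomorphic in $\D/\langle\Om\rangle$.

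\begin{Lem}\label{quot}
Lemma \ref{exc}(a) remains true in $\D/\langle\Om\rangle$ for $\la,\mu\notin\Om$.
\end{Lem}

\begin{proof}
Remove the elements $\nu\in\Om$ one at a time. Each step changes $\RHom(\cO(\la),\cO(\mu))$ by a cone with the complex
$$\RHom(\cO(\nu),\cO(\mu))\otimes_R\RHom(\cO(\la),\cO(\nu)).$$
This complex is perfect, and it vanishes unless $\mu\prec\nu\prec\la$.
\end{proof}

\subsection{Geometry in rank one}\label{rankone}
Fix an orbit $\bo$ with class $\al$. Write $s\in W_f$ for its reflection and $\ep=\ep_{H_{\al,0}}$. Let $\LP\supset\LB$ be the corresponding parabolic subgroup. We work over $R_0$ for the moment, with the proper map
$$\pi:Y=\LP\times^{\LB}\LB\tau\to\LP\tau .$$
The smooth scheme $Y$ parametrizes pairs $(g,b)\in\LP\tau\times\LP/\LB$ with $gb=b$.

The Jacobian of $\pi$ at $g\in\LB\tau$ is $\det(1-\mathrm{Ad}\,g\mid\check{\mathfrak p}/\check{\mathfrak b})$. The simple root spaces are permuted cyclically by $\tau$, and contribute $1-y$. For the second kind there are also root spaces of height two. These contribute $1+y$, since the pinned involution of $SL_3$ acts on the highest root space by $-1$. By \eqref{eps}, \emph{the Jacobian ideal of $\pi$ is generated by $\ep$}.

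Let $m$ be the number of connected components of $\bo$. Then $\LP/\LB$ is a product of $m$ flag varieties, which $g$ permutes cyclically. So $Y$ is the fixed scheme of $g^m$ on the first factor. We write equations for it in $\LP\tau\times\mathbb P$, for a projective space $\mathbb P$.

For the first kind, the factor is $\mathbb P=\mathbb P^1$, and $g^m$ acts on it through an invertible linear map. Thus $Y$ is the zero scheme of an invariant section of the tangent bundle $\cO(\al_1)$.

For the second kind, the relevant simple factor of $\LG$ is $SL_{2n+1}$, and $g^m$ defines a nondegenerate bilinear form on its standard representation. This induces a nondegenerate form $\beta$ on the middle subquotient $N$ of rank three, on which $\LP$ acts. The weights of $N$ have classes $\al,0,-\al$. A flag $l\subset\Pi\subset N$ is fixed if and only if $\beta(l,\Pi)=0=\beta(\Pi,l)$. In a basis $e_1,e_2,e_3$ of $N$, put
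$$v=(\beta_{23}-\beta_{32})e_1+(\beta_{31}-\beta_{13})e_2+(\beta_{12}-\beta_{21})e_3.$$
This is the alternating form $\beta-\beta^{t}$, regarded as an element of $N\otimes\det N^*$. If $\beta_{11}=0$, then $\beta(v,e_1)=\beta_{12}\beta_{31}-\beta_{13}\beta_{21}$. The latter vanishes exactly when the unimodular forms $\beta(e_1,\cdot)$ and $\beta(\cdot,e_1)$ have the same kernel. So, with $\mathbb P=\mathbb P(N)$ and $l=\langle x\rangle$, the scheme $Y$ is the complete intersection
\begin{equation}\label{conic}
\beta(x,x)=0,\qquad\beta(v,x)=0.
\end{equation}
The line bundle $l^{-1}$ restricts to $\cO(\al)$ on $Y$.

For $\al^*(\la)\ge0$ let $[\la]=\{\la,\la-\al,\dots,s\la\}$. For $\al^*(\la)<0$ let $[\la]=\emptyset$.

\begin{Lem}\label{koszul}
a) $\pi_*\cO_Y$ is a vector bundle of rank two containing $\cO$ as a subbundle.

b) Let $\al^*(\la)>0$. There is a $\LP$-module $M$ with weights in $[\la]$, in which $\la$ and $s\la$ occur once, and a map $M\otimes\cO\to\pi_*\cO(\la)$ with surjective adjoint. Its cone is an iterated extension of shifts of bundles attached to $\LP$-modules with weights in $[\la-\al]$.
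\end{Lem}

\begin{proof}
Every $\cO(\la)$ is the restriction of an equivariant line bundle on $\mathbb P$. Its degree $n$ is $\al^*(\la)$ for the first kind, and $\al^*(\la)/2$ for the second. Twist the Koszul resolution of $\cO_Y$ by this bundle. Apart from the leading term, its terms have degree $n-2$ for the first kind, and degrees $n-1,n-2,n-3$ for the second.

If $n=0$, only the leading and the last terms have cohomology, and each contributes a line bundle in degree $0$. This gives (a). If $n>0$, no term has higher cohomology. Let $M$ be the sections of the leading term. The sections of the other terms have weights in $[\la-\al]$; here we use that $\det N$ has class $0$. This gives (b).
\end{proof}

Let $St=Y\times_{\LP\tau}Y$, and let $\cI\subset\cO_{St}$ be the ideal of the diagonal. Two Borel subgroups fixed by $g$ are in $\tau$-invariant relative position, that is, in position $1$ or $s$. So $St$ is the union of the diagonal and the open stratum
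$$\LP\times^{\LT\LU_P}(\LT\LU_P)\tau,$$
where $\LU_P$ is the unipotent radical of $\LP$. On the open stratum the two maps to $\Spec R_0$ differ by $s$. Both strata are smooth over $R_0$ and have the dimension of $Y$.

Now $St$ is locally cut out of $Y\times\LP/\LB$ by $\dim\LP/\LB$ equations. Hence it is a local complete intersection, the fiber product is Tor-independent, and $\cO_{St}$ is torsion-free over $R_0$. Where $\ep$ is invertible, $\pi$ is \'etale and $St$ is the disjoint union of the two strata.

Put $z=e^{\sum\omega_i}$, the sum being over the fundamental weights indexed by $\bo$. Then $z-s(z)$ is $\ep$ times a unit. The lattice $X_*(T)^\Gamma$ is the direct sum of $\mathbb Z\sum\omega_i$ and its $s$-invariants, so $1,z$ is a basis of $R_0$ over $R_0^s$. Put
$$\delta=z\otimes1-1\otimes s(z)\in R_0\otimes_{R_0^s}R_0.$$
Then $1,\delta$ is a basis for either $R_0$-module structure. The quotient by $\delta$ is the graph of $s$.

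\begin{Lem}\label{push}
a) $R_0^s$ consists of functions on $\LP\tau$, and $\pi_*\cO_Y=\cO\otimes_{R_0^s}R_0$.

b) The ideal $\Ann(\cI)$ is generated by $\delta$ and is isomorphic to $\cO_{St}/\cI$. The sheaf $\cO_Z:=\cO_{St}/\delta$ is torsion-free over $R_0$.
\end{Lem}

\begin{proof}
a) Locally $\pi_*\cO_Y=\cO\oplus\cO\xi$. This quadratic algebra has an involution $\xi\mapsto\bar\xi$. By the description of $St$, the involution restricts to $s$ on $R_0$. So $R_0^s\subset\cO$. Write $z=f+d\xi$; then $d(\xi-\bar\xi)$ generates $(\ep)$.

Over a point of codimension one $\pi$ is finite, so its Jacobian ideal there is $(\xi-\bar\xi)$. That ideal is also $(\ep)$. Thus $d$ is a unit in codimension one, and hence everywhere.

b) We have $\delta\cI=0$ and $\cI\cap\Ann(\cI)=0$. Indeed, both hold after inverting $\ep$, and $\cO_{St}$ is torsion-free. We use Wiebe's lemma \cite[\S2.3]{BH}: if $f_i=\sum a_{ij}x_j$, where $(f_i)$ and $(x_j)$ are regular sequences of the same length, then $(f):(x)=(f,\det(a_{ij}))$.

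Apply it to the equations of $St$ and of the diagonal in $Y\times\LP/\LB$. On the diagonal, the determinant restricts to the Jacobian of $\pi$. So restriction maps $\Ann(\cI)$ isomorphically onto $\ep\cO_Y$, and $\delta$ maps to a generator. Finally, $\cO_{St}/\Ann(\cI)$ is torsion-free because $\cO_{St}$ is.
\end{proof}

\subsection{The functor for a finite wall}
Make the flat base change $R_0^s\to R^s$ and divide by $\LP$, keeping the same notation. Then $Y$ becomes $\Y$. The kernels $\cO_{St}$, $\cO_Z$, $\cI$ define endofunctors $\Theta=\pi^*\pi_*$, $\sT$, $\sT'$ of $\D$. Lemma \ref{push}(b) gives triangles
\begin{equation}\label{two}
\Id\xrightarrow{\,i\,}\Theta\xrightarrow{\,q\,}\sT\to,\qquad\sT'\to\Theta\xrightarrow{\,c\,}\Id\to .
\end{equation}
Here $c$ is the counit of adjunction, $ic=\delta$, and $ci$ is $\ep$ times a unit. The functors $\sT,\sT'$ are $s$-semilinear, since $\delta$ kills their kernels.

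\begin{Lem}\label{inv}
$\sT'$ is inverse to $\sT$, and $\sT\pi^*\cong\pi^*$.
\end{Lem}

\begin{proof}
Let $u:\Id\to\pi_*\pi^*$ be the unit. By Lemma \ref{push}(a), $\Theta\pi^*=\pi^*\otimes_{R^s}R$. Moreover $i=\delta\circ\pi^*u$ on $\pi^*$, because $c\circ\pi^*u$ is the identity. Since $1,\delta$ is a basis, $q\circ\pi^*u:\pi^*\to\sT\pi^*$ is an isomorphism. In the same way $\pi_*q\circ u:\pi_*\to\pi_*\sT$ is an isomorphism.

We obtain isomorphisms $\Theta\cong\sT\Theta$ and $\Theta\cong\Theta\sT$. By the triangle identities of the adjunction, they identify both $\sT c:\sT\Theta\to\sT$ and $c\sT:\Theta\sT\to\sT$ with $q$. Hence $\sT\sT'$ and $\sT'\sT$ are both isomorphic to the fiber of $q$, which is $\Id$.
\end{proof}

\begin{Lem}\label{string}
If $\al^*(\la)=0$, then $\sT\cO(\la)\cong\cO(\la)$. If $\al^*(\la)>0$, then
$$\sT\cO(s\la)\equiv\cO(\la)\ \text{ mod }[\la-\al],\qquad
\sT\cO(\la)\equiv\cO(s\la)\ \text{ mod }[\la-\al]\cup\{\la\}.$$
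\end{Lem}

\begin{proof}
In the first case $\cO(\la)$ is a pull-back under $\pi$, and Lemma \ref{inv} applies. We prove the rest by induction on $\al^*(\la)$, together with the statement that $\sT^{\pm1}$ preserve $\langle[\la]\rangle$.

By Lemma \ref{koszul}(b), modulo $[\la-\al]$ the fiber $\sT^{-1}\cO(\la)$ of $c$ agrees with the kernel of $M\otimes\cO\to\cO(\la)$. So $\sT^{-1}\cO(\la)\equiv\cO(s\la)$. Applying $\sT$, which preserves $\langle[\la-\al]\rangle$, gives the first congruence.

For any $\mu$, the cone of $\sT^{-1}\cO(\mu)\to\sT\cO(\mu)$ is $\cO(\mu)/\ep$. Taking $\mu=\la$ gives the second congruence. Taking $\mu=s\la$ completes the proof that $\langle[\la]\rangle$ is preserved.
\end{proof}

\subsection{The functor for an affine wall}\label{affine}
Put $\sT_0=\sT$ and $\Theta_0=\Theta$. For the first kind choose $\omega\in\La$ with $\al^*(\omega)=1$. Define
$$\sT_1(M)=\begin{cases}\cO(\omega)\otimes\sT(\cO(-\omega)\otimes M)&\text{for the first kind,}\\
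\cO(\al)\otimes\sT^{-1}(M)&\text{for the second kind.}\end{cases}$$

\begin{Lem}\label{A3}
There is a functor $\Theta_1$ such that $\sT_1,\Theta_1$ satisfy (A3) with the element $1-y$.
\end{Lem}

\begin{proof}
For the first kind, conjugate \eqref{two} by $\cO(\omega)$. For the second kind we construct the triangle \eqref{tri}.

A point of $St$ gives a form $\beta$ and two fixed flags $(l,\Pi)$, $(l',\Pi')$. The pairing $\beta(l,l')$ vanishes on the diagonal and nowhere on the open stratum. As $\delta\cI=0$, it defines a map
$$\phi:\cO_Z\otimes l\otimes l'\to\cI.$$
This map is injective, since it is so after inverting $\ep$ and $\cO_Z$ is torsion-free. Its cokernel is the ideal of the diagonal in the subscheme $\{l'\subset\Pi\}$ of $St$.

Choose a local basis with $l=\langle e_1\rangle$ and $\Pi=\langle e_1,e_2\rangle$. Then $\beta_{11}=\beta_{12}=\beta_{21}=0$, while $\beta_{22},\beta_{13},\beta_{31}$ are units. For $l'=\langle x_1e_1+x_2e_2\rangle$, the equations \eqref{conic} become
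$$\beta_{22}\,x_2^2=0,\qquad(\beta_{31}-\beta_{13})\,\beta_{22}\,x_2=0.$$
The pinned involution corresponds to a symmetric antidiagonal form, so $\beta_{13}/\beta_{31}=y^{\pm1}$. The cokernel of $\phi$ is therefore $(x_2)/(x_2^2,(1-y)x_2)$. Invariantly, it is the line bundle $l\otimes(\Pi/l)^{-1}\cong\cO(-\al)$ on the diagonal, reduced modulo $1-y$.

Now twist by $\cO(\al)$ in the output variable. The source and target of $\phi$ become the kernels of $\sT_1^{-1}$ and $\sT_1$, and the cokernel becomes the kernel of $\Id\otimes R/(1-y)$.
\end{proof}

\subsection{Mutation}\label{mut}
For a point $x$ of the apartment put
$$\Om_x(\la)=\{\mu\in\La:\ |\mu-x|<|\la-x|\}.$$
Let $\Delta^x_\la$ and $\nabla^x_\la$ be the projections of $\cO(\la)$ to the left and right orthogonals of $\langle\Om_x(\la)\rangle$.

Say that an autoequivalence $\Psi$ \emph{moves $x$ by $w\in W$} if it is $w$-semilinear and
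$$\Psi\cO(\la)\equiv\cO(w\la)\ \text{ mod }\Om_{wx}(w\la)\qquad\text{for all }\la.$$
By induction on the distance, $\Psi$ then maps $\langle\Om_x(\la)\rangle$ onto $\langle\Om_{wx}(w\la)\rangle$. Hence
$$\Psi\Delta^x_\la\cong\Delta^{wx}_{w\la},\qquad\Psi\nabla^x_\la\cong\nabla^{wx}_{w\la}.$$
The notion is compatible with composition and inverses. Tensoring by $\cO(\nu)$ moves every point by the translation $\nu$.

\begin{Lem}\label{move}
Let $j\in\{0,1\}$, and let $\sigma$ be the reflection in $H_{\al,j}$. Then $\sT_j$ moves by $\sigma$ every $x$ with $j-1<\al^*(x)<j$.
\end{Lem}

\begin{proof}
Let $j=0$, and put $b=\al^*(sx)\in(0,1)$. On a line $\la+\mathbb Z\al$, the distance from $\mu$ to $sx$ increases with $|\al^*(\mu)-b|$. Let $n=\al^*(\la)>0$. This quantity equals $n+b$ at $s\la$, and $n-b$ at $\la$. On $[\la-\al]$ it is at most $n-2+b<n-b$. So Lemma \ref{string} gives the claim. The case $j=1$ follows by composing with translations.
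\end{proof}

For $w\in W_f$, the alcove $wA$ lies in one of the strips $-1<\al^*<0$ and $0<\al^*<1$, for every simple $\al$. Write $w$ as a product of simple reflections, and use $\sT$ or $\sT^{-1}$ at each step according to the strip. We obtain an autoequivalence $\Psi_w$ which moves every $x\in A$ by $w$.

\begin{Lem}\label{const}
For $x\in A$, the objects $\Delta_\la=\Delta^x_\la$ and $\nabla_\la=\nabla^x_\la$ are independent of $x$. They satisfy (A1).
\end{Lem}

\begin{proof}
Let $\la\ne\mu$ be equidistant from $x$. We claim that $\RHom(\cO(\la),\cO(\mu))=0$ in $\D/\langle\Om_x(\la)\rangle$. If not, apply $\Psi_w$ and Lemma \ref{quot} to get $w\mu\preceq w\la$ for all $w\in W_f$. Since $\sum_ww(\la-\mu)=0$, this forces $\la=\mu$.

Thus $\nabla^x_\mu$ is right orthogonal, and $\Delta^x_\mu$ is left orthogonal, to every $\cO(\la)$ with $\la\ne\mu$ and $|\la-x|\le|\mu-x|$. For $x'$ near $x$, the set $\Om_{x'}(\mu)$ contains $\Om_x(\mu)$ and consists of such $\la$. So $\Delta^x_\mu$ and $\nabla^x_\mu$ are locally constant in $x$, and hence constant on $A$.

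If $\la,\mu$ are at different distances from $x$, then $\RHom(\Delta_\la,\nabla_\mu)=0$ by definition. If they are equidistant, this complex is computed in the quotient. There it is $0$ or $R$, by the claim and Lemma \ref{quot}. The $\Delta_\la$ generate $\D$ by Lemma \ref{exc}(b). Finally, if $\la\in\bar A$, choose $x$ so close to $\la$ that $\Om_x(\la)$ is empty. Then $\Delta_\la=\cO(\la)=\nabla_\la$.
\end{proof}

\subsubsection{Proof of Proposition \ref{coh}}
Let $s$ now be the reflection in any wall $H$ of $A$. There are $w\in W_f$, a simple $\al$ and $j\in\{0,1\}$ such that $wH=H_{\al,j}$ and $wA$ lies in the strip $j-1<\al^*<j$. For a wall through the origin, take $w=1$ and $j=0$. Put
$$\sT_s=\Psi_w^{-1}\sT_j\Psi_w,\qquad\Theta_s=\Psi_w^{-1}\Theta_j\Psi_w.$$
Then $\sT_s$ is $s$-semilinear. Axiom (A3) holds by \eqref{two}, Lemma \ref{A3} and \eqref{eps}.

Let $\sigma$ be the reflection in $H_{\al,j}$. To prove (A2), take $\la$ with $\al^*(\la)\le j$ and put $\mu=\sigma\la$. By Lemma \ref{const}, it suffices to find one point $x\in wA$ with
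\begin{equation}\label{goal}
\sT_j\nabla^x_\la\cong\nabla^x_\mu,\qquad\sT_j^{-1}\Delta^x_\la\cong\Delta^x_\mu .
\end{equation}
Choose $x_0$ in the face of $wA$ on $H_{\al,j}$, so general that $\la$ and $\mu$ are the only points of $\La$ at distance $|\la-x_0|$ from it. Take $x\in wA$ close to $x_0$, and put $\Om=\Om_{x_0}(\la)$. Then $\Om_x(\la)=\Om=\Om_{\sigma x}(\mu)$. If $\mu=\la$, then \eqref{goal} follows at once from Lemma \ref{move}.

Otherwise $\Om_x(\mu)=\Om\cup\{\la\}$ and $\Om_{\sigma x}(\la)=\Om\cup\{\mu\}$. Since $\la\prec\mu$, Lemma \ref{quot} gives $\RHom(\cO(\la),\cO(\mu))=0$ in $\D/\langle\Om\rangle$. Therefore
$$\nabla^{\sigma x}_\mu\cong\nabla^x_\mu,\qquad\Delta^{\sigma x}_\la\cong\Delta^x_\la.$$
Lemma \ref{move} gives $\sT_j\nabla^x_\la\cong\nabla^{\sigma x}_\mu$ and $\sT_j\Delta^x_\mu\cong\Delta^{\sigma x}_\la$. This proves \eqref{goal}. \qed

\section{Proof of Theorems \ref{main} and \ref{deformed}}

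\subsection{Adjoint groups}
Theorem \ref{deformed} follows from Theorem \ref{unique} and Propositions \ref{IW} and \ref{coh}.

The element $t$ defines a homomorphism $R\to E$. Extension of scalars gives functors $\hD\to\DIW(t)$ and $D^b\Coh(\Y)\to D^b\Coh(\U_t)$. Both satisfy
$$\RHom(M_E,M'_E)\cong\RHom(M,M')\otimes^L_RE.$$
For the first functor this is checked on the pairs $\Delta_\la,\nabla_\mu$, and for the second on line bundles. The images of both functors generate their targets.

Maps between objects of $\mathcal T$ form free modules in degree $0$. So both targets are the idempotent completion of $K^b(\mathcal T\otimes_RE)$. This gives the equivalence $\Phi$. As in the proof of Theorem \ref{unique}, it matches standard objects and costandard objects.

\subsection{Wakimoto sheaves}
Let $t=1$, and put $J'_\la=\Delta_0*J_\la$. For $\Om\subset\La$ a finite lower set, $\D_\Om$ now denotes the subcategory of $\DIW(1)$ generated by the $\Delta_\mu$, $\mu\in\Om$. The computations of section \ref{constr} also hold over $E$, where $\sT_s$ and $\sT_s^{-1}$ are convolution with $j_{s*}$ and $j_{s!}$.

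\begin{Lem}\label{wak}
a) $J'_\la$ is isomorphic to $\nabla_\la$ modulo $\D_{<\la}$.

b) $\Hom^\bullet(J'_\la,J'_\mu)=0$ unless $\mu\preceq\la$.
\end{Lem}

\begin{proof}
a) For $w\in W$, the object $j_{w*}^{-1}*j_{ws*}$ is $j_{s*}$ or $j_{s!}$. We have $J_\la=j_{w_\nu*}^{-1}*j_{w_\nu w_\la*}$ for sufficiently dominant $\nu$. By telescoping, $J_\la$ is a convolution of such factors along any reduced expression of $w_\la$.

Choose an expression consisting of an element of $W_f$, then an element of length zero, then simple reflections, such that the last two parts form the minimal element of $W_fw_\la$. The first factors fix $\Delta_0$. The element of length zero takes it to $\nabla_{\la_0}$ with $\la_0\in\bar A$. Each later factor passes from some $\mu$ to $s\mu>\mu$. Both $\sT_s$ and $\sT_s^{-1}$ take $\D_{<\mu}$ into $\D_{<s\mu}$. By (A2), both take $\nabla_\mu$ to $\nabla_{s\mu}$ modulo $\D_{<s\mu}$.

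b) For sufficiently dominant $\nu$, convolution with the invertible object $J_\nu$ takes $J'_\la,J'_\mu$ to $\nabla_{\la+\nu},\nabla_{\mu+\nu}$. A nonzero map between shifts of these forces $\mu+\nu\le\la+\nu$. For dominant elements this implies $\mu+\nu\preceq\la+\nu$.
\end{proof}

Fix a general $x\in A$. Distance from $x$ is a total order on $\La$ refining $\le$. We prove $\Phi\cO(\la)\cong J'_\la$ by induction along it. Put $\Om=\Om_x(\la)$, $M=\Phi\cO(\la)$ and $M'=J'_\la$. Both $M$ and $M'$ are isomorphic to $\nabla_\la$ modulo $\D_\Om$.

Refine $\preceq$ to a total order. Let $\D'$ and $\D''$ be generated by the objects $J'_\mu\cong\Phi\cO(\mu)$, $\mu\in\Om$, with $\mu$ respectively before and after $\la$ in this order. Together they generate $\D_\Om$. By Lemmas \ref{exc} and \ref{wak},
$$\Hom^\bullet(\D',\,M\oplus M')=\Hom^\bullet(M\oplus M',\,\D'')=\Hom^\bullet(\D',\D'')=0.$$
So $\End(M\oplus M')$ is unchanged when we divide first by $\D''$ and then by $\D'$. The isomorphism between $M$ and $M'$ in the quotient therefore lifts. This proves Theorem \ref{main} for adjoint groups.

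\subsection{Arbitrary groups}\label{general}
The lattice $Q$ embeds in $\La$, and $\La/Q=\pi_1(G)_\Gamma$. We show that both categories are direct sums over $\omega\in\La/Q$, and that each summand is equivalent to the summand for $G_{ad}$ indexed by the image $\bar\omega$.

On the constructible side the summands are the connected components of $\Fl$ \cite{PR,Zh}. The map from the component $\omega$ to the component $\bar\omega$ is proper and bijective on each Schubert variety, by the Bruhat decomposition. So it is a universal homeomorphism. It matches the orbits and the characters $\psi$, and $\cL_t$ is by definition pulled back from $G_{ad}$. It therefore gives an equivalence of summands, which preserves $\Delta_0*J_\la$ when $t=1$.

On the coherent side, Lemma \ref{exc} gives the decomposition: the summand $\omega$ is generated by the $\cO(\la)$ with $\la\in\omega$. Consider pull-back along the homomorphism $\LT_{sc}^\Gamma\to\LT^\Gamma$. It takes these line bundles bijectively to the line bundles indexed by $\bar\omega$. It preserves $\RHom(\cO(\la),\cO(\mu))$, since for both groups this is the part of weight $\la-\mu\in Q$ in the same Hochschild complex. So it is an equivalence of summands.

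Theorem \ref{main} for $G$ now follows from the adjoint case. \qed

\begin{thebibliography}{ALWY}
\bibitem[Abe]{Abe} N.~Abe, \emph{A bimodule description of the Hecke category}, Compos. Math. 157 (2021).
\bibitem[AR]{AR} P.~Achar, S.~Riche, \emph{Central sheaves on affine flag varieties}, Panor. Synth. 64, SMF, 2025.
\bibitem[ALWY]{ALWY} J.~Ansch\"utz, J.~Louren\c{c}o, Z.~Wu, J.~Yu, \emph{Gaitsgory's central functor and the Arkhipov--Bezrukavnikov equivalence in mixed characteristic}, arXiv:2311.04043.
\bibitem[AB]{AB} S.~Arkhipov, R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009), 135--183.
\bibitem[Ba]{Ba} K.~Bando, \emph{Derived Satake category and affine Hecke category in mixed characteristics}, preprint, 2023.
\bibitem[Be]{Be} R.~Bezrukavnikov, \emph{Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves}, Invent. Math. 166 (2006).
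\bibitem[BR1]{BR1} R.~Bezrukavnikov, S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem[BR2]{BR2} R.~Bezrukavnikov, S.~Riche, \emph{On two modular geometric realizations of an affine Hecke algebra}, arXiv:2402.08281.
\bibitem[BY]{BY} R.~Bezrukavnikov, Z.~Yun, \emph{On Koszul duality for Kac--Moody groups}, Represent. Theory 17 (2013).
\bibitem[BS1]{BS1} B.~Bhatt, P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem[BS2]{BS2} B.~Bhatt, P.~Scholze, \emph{The pro-\'etale topology for schemes}, Ast\'erisque 369 (2015).
\bibitem[BH]{BH} W.~Bruns, J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.
\bibitem[Ci]{Ci} R.~\c{C}ilo\u{g}lu, \emph{Perverse sheaves on twisted affine flag varieties and Langlands duality}, arXiv:2411.02648.
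\bibitem[DLYZ]{DLYZ} G.~Dhillon, Y.~W.~Li, Z.~Yun, X.~Zhu, \emph{Endoscopy for metaplectic affine Hecke categories}, arXiv:2507.16667.
\bibitem[DT]{DT} G.~Dhillon, J.~Taylor, \emph{The universal monodromic Arkhipov--Bezrukavnikov equivalence}, arXiv:2501.14156.
\bibitem[HR]{HR} T.~Haines, M.~Rapoport, \emph{On parahoric subgroups}, appendix to \cite{PR}.
\bibitem[KP]{KP} T.~Kaletha, G.~Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge University Press, 2023.
\bibitem[LY]{LY} G.~Lusztig, Z.~Yun, \emph{Endoscopy for Hecke categories, character sheaves and representations}, Forum Math. Pi 8 (2020).
\bibitem[MR]{MR} C.~Mautner, S.~Riche, \emph{Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture}, J. Eur. Math. Soc. 20 (2018).
\bibitem[PR]{PR} G.~Pappas, M.~Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. 219 (2008), 118--198.
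\bibitem[Ro]{Ro} R.~Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. 8 (2008).
\bibitem[So]{So} W.~Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990).
\bibitem[Ta]{Ta} J.~Taylor, \emph{The tilting property of Whittaker averaged central sheaves}, arXiv:2606.25387.
\bibitem[Ti]{Ti} J.~Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, Part 1 (1979).
\bibitem[Zh]{Zh} X.~Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).
\end{thebibliography}

\end{document}
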